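\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{lem}{Lemma}
\newtheorem{prp}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{thm}{Theorem}
\newcommand{\qed}{\hfill$\Box$\medskip}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\spn}[1]{\langle #1\rangle}

\title{\bf Difference sets with new parameters}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
The known $(v,k,\lambda)$ difference sets with $\gcd(v,k-\lambda)>1$ belong to five
parameter families, the last of which was found in 1997. We construct infinitely many
further families, in abelian groups among others, and with orders that are powers of
any given prime. The first examples have parameters $(4131,945,216)$ and
$(26624,5056,960)$. In characteristic two we also obtain strongly regular graphs with
the same parameters.
\end{abstract}

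\section{Introduction}

A $(v,k,\lambda)$ {\em difference set} is a $k$-subset $D$ of a group of order $v$ such
that each nonidentity element is a quotient of two elements of $D$ in exactly $\lambda$
ways. Equivalently, the incidence matrix $N$ of the translates of $D$ satisfies
$NN^\top=nI+\lambda J$, where $n=k-\lambda$ is the {\em order} and $J$ is the all-one
matrix. The numbers $n$ and $\lambda$ determine $v$ and $k$, and complementation
replaces $\lambda$ by $n(n-1)/\lambda$.

The classical examples of Singer and Paley have $\gcd(v,n)=1$. For $\gcd(v,n)>1$ five
parameter families are known (see \cite[Chapter VI]{BJL} and \cite{JPS}). In each of
them $n=\rho^2$, and after complementing if necessary $\lambda=c\rho(\rho+1)$, with $c$
as follows ($r$ denotes a prime power).
\begin{center}
\begin{tabular}{lcl}
family & $c$ & $\rho$\\ \hline
Hadamard (Menon) & $1$ & \\
McFarland \cite{M} & $r-1$ & a power of $r$\\
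Spence \cite{S} & $1/2$ & a power of $3$\\
Davis and Jedwab \cite{DJ} & $1/3$ & an odd power of $2$\\
Chen \cite{C} & $(r-1)/(r+1)$ & an odd power of $r$
\end{tabular}
\end{center}
The last two families date from 1997. To our knowledge it has been open since then
whether any other parameters with $\gcd(v,n)>1$ occur. In this paper we show that they
do. We obtain $c=(q-1)/(q^2-q+1)$ for every prime power $q$, and in characteristic two
we obtain every $c=g/(2^a-g)$, with $g$ odd and $a\geq3$, that passes a necessary
divisibility test.

The incidence graph of a difference set has all but two eigenvalues equal to
$\pm\rho$, so its adjacency matrix $A$ makes $A^2-\rho^2I$ positive semi-definite of
rank two. Cioab\u{a}, Haemers, Vermette and Wong \cite{CHVW} classified the graphs with
this property for $\rho=1$. Their examples are explained by equitable partitions:
multiples of $J$ can be added to the blocks without affecting the eigenvalues that do
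not come from the quotient matrix. Our graphs, with $\rho>1$, also have equitable partitions. The
quotient will be $\rho(gJ+I)$, whose nonprincipal eigenvalues equal $\rho$ for every
$g$. The task is to find blocks that realize it.

The resulting criterion (Lemma~\ref{assemble}) is a case of the covering extended
building sets of Davis and Jedwab \cite{DJ}, which go back to McFarland \cite{M}. What
is new is the choice of blocks, and the partitions of projective spaces that make them
fit together. One partition is explicit. The others come from an existence proof which
combines Wilson's cyclotomic method \cite{Wi} with absorption of an integral solution, a
strategy from design theory that was used over finite fields in \cite{KSS}.

\section{Basics and tools}

We need the standard lemma on equitable partitions (\cite[Lemma 1]{CHVW}) in the
following form.

\begin{lem}\label{partition}
Let a square matrix $N$ be partitioned into square blocks of equal size, each with
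constant row and column sums, and let $Q$ be the matrix of these sums.
\begin{itemize}
\item[$(i)$] On the vectors that are constant on each part, $NN^\top$ acts as $QQ^\top$.
\item[$(ii)$] The orthogonal complement of these vectors is invariant under $NN^\top$,
and the action there does not change if multiples of $J$ are added to the blocks of $N$.
\end{itemize}
\end{lem}

Let $\F=\F_q$, and let $P(V)$ be the set of points (one-dimensional subspaces) of an
$\F$-space $V$. We often name a point by a vector that spans it. Fix a nontrivial
additive character $\omega$ of $\F$, and put $\chi_s(x)=\omega(s\cdot x)$.

A {\em pattern} is a subset $S$ of some $P(\F^m)$. If a linear map
$\varphi:\F^m\to V$ is nonzero on every point of $S$, we call the multiset $\varphi(S)$
an {\em image} of $S$. An image without repeated points is a {\em copy}. We call $S$ a
{\em $(K,h)$-pattern} if some $(0,1)$-valued function $f$ on $\F^m$ has the form
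\[
f=\frac{K}{h}+\frac1h\sum_{\spn{s}\in S}c_s\chi_s ,\qquad |c_s|=1,
\]
where the sum is over all nonzero vectors $s$ that span a point of $S$. Parseval's
identity gives $(q-1)|S|=K(h-K)$.

The parameters of our difference sets will be
\begin{equation}\label{par}
v=th\rho,\quad k=(tg+1)\rho,\quad \lambda=\frac{g\rho(\rho+1)}{h-g},
\quad\mbox{where}\quad t=\frac{(\rho-1)h+2g}{g(h-g)} .
\end{equation}

\begin{lem}\label{assemble}
Let $|V|=h\rho$. Suppose $P(V)$ is partitioned into one copy of a $(g+1,h)$-pattern and
some copies of a $(g,h)$-pattern. Then the number of parts is the number $t$ in
$(\ref{par})$, and for every group $T$ of order $t$ the group $T\times V$ contains a
difference set with parameters $(\ref{par})$ and order $\rho^2$.
\end{lem}
{\bf Proof}.
If there are $t$ parts, then $(t-1)g(h-g)+(g+1)(h-g-1)=h\rho-1$, which is the formula
for $t$. Index the parts by $T$. Suppose part $\tau$ is a copy $\varphi(S)$ of a
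$(K_\tau,h)$-pattern with function $f$. Then
$f\circ\varphi^\top=K_\tau/h+\frac1h\sum c_s\chi_{\varphi(s)}$ is the indicator function
of a set $D_\tau\subseteq V$. The vectors $\varphi(s)$ are distinct and nonzero. Hence
$|D_\tau|=K_\tau\rho$, and for $y\neq0$ the sum of $\chi_y$ over $D_\tau$ has modulus
$\rho$ if $\spn y$ is in part $\tau$, and is zero otherwise.

Let $M_\tau$ have $(x,y)$-entry $1$ if $x-y\in D_\tau$, and $0$ otherwise. Let $L$ be a
Latin square with symbol set $T$, and let $N$ have blocks $M_{L(i,j)}$. Subtracting
multiples of $J$ turns $M_\tau$ into $M'_\tau=M_\tau-(K_\tau/h)J$. The characters are
common eigenvectors of these matrices and their transposes, and therefore
\[
M'_\sigma M_\tau'^{\top}=O\quad(\sigma\neq\tau),\qquad
\sum_\tau M'_\tau M_\tau'^{\top}=\rho^2\Bigl(I-\frac{1}{|V|}J\Bigr).
\]
So $NN^\top=\rho^2I$ on the space in Lemma~\ref{partition}$(ii)$. The quotient matrix is
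$Q=\rho(gJ+\Pi)$ for a permutation matrix $\Pi$, and $QQ^\top=\rho^2I+\rho^2g(gt+2)J$.
It follows that $NN^\top=\rho^2I+\lambda J$ with
$\lambda=\rho g(gt+2)/h=g\rho(\rho+1)/(h-g)$. For $L(\sigma,\tau)=\sigma\tau^{-1}$, the
matrix $N$ is the incidence matrix of the translates of $\{(\tau,x):x\in D_\tau\}$.
\qed

For example, a single point is a $(q-1,q)$-pattern and the empty set is a
$(q,q)$-pattern. This gives the complements of McFarland's difference sets.

Our first new patterns consist of concurrent lines. A {\em star} is a union of $q-1$
lines through a point, its centre. An {\em open star} is a union of $q$ lines through a
point, with that point removed. They have $q^2-q+1$ and $q^2$ points, respectively.

\begin{lem}\label{star}
The stars are the copies of a $(q-1,q^2)$-pattern, and the open stars are the copies of
a $(q,q^2)$-pattern.
\end{lem}
{\bf Proof}.
Let $C=\F\setminus\{0\}$ or $C=\F$. Take a space with basis $b$, $b_c$ $(c\in C)$ and
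corresponding coordinates $x$, $x_c$. Let $f=1$ if $x=c$ and $x_c=0$ for some $c\in C$,
and $f=0$ otherwise. Then
\[
f=q^{-2}\sum_{c\in C}\ \sum_{\mu,\nu\in\F}\omega(-\mu c)\,\chi_{\mu b+\nu b_c}.
\]
The constant term is $|C|/q^2$, and the characters with $\nu\neq0$ have coefficients of
modulus $q^{-2}$. For $\mu\neq0$ the coefficient of $\chi_{\mu b}$ is $-q^{-2}$ in the
first case and $0$ in the second. So the pattern consists of the lines $\spn{b,b_c}$,
with or without the point $b$.
\qed

Next we recall a familiar way to enlarge a partition (compare \cite{B}).

\begin{lem}\label{lift}
Suppose $P(W)$ is partitioned into copies of $S\subseteq P(\F^m)$. If $\dim U\geq m$, or
if $S$ is the star pattern and $\dim U\geq2$, then $P(W\oplus U)\setminus P(U)$ can be
partitioned into copies of $S$.
\end{lem}
{\bf Proof}.
Give $U$ the structure of an extension field of $\F$. There is a linear map
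$\iota:\F^m\to U$ that is nonzero on each point of $S$. (For the star, send $b$ to $1$
and each $b_c$ to an element outside $\F$.) For every part $\varphi(S)$ and every
$c\in U$, take the copy given by $s\mapsto(\varphi(s),c\,\iota(s))$. For fixed $s$, the
second component runs through $U$ once.
\qed

The last tool is a version of Wilson's lemma on cyclotomic classes \cite{Wi}.

\begin{lem}\label{weil}
Let $y_1,\ldots,y_r$ span distinct points of $\F^M$. Let $U$ be an extension field of
$\F$, and let $C_1,\ldots,C_r$ be cosets of a subgroup $C$ of index $I$ in $U^*$. If
$|U|$ is large enough in terms of $r$ and $I$, then there is an $\F$-linear map
$\psi:\F^M\to U$ with $\psi(y_i)\in C_i$ for all $i$.
\end{lem}
{\bf Proof}.
We count the $x\in U^M$ with $y_i\cdot x\in C_i$ for all $i$. Their number is
\[
I^{-r}\sum_{\eta_1,\ldots,\eta_r}\ \prod_i\overline{\eta_i(C_i)}
\sum_{x\in U^M}\prod_i\eta_i(y_i\cdot x),
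\]
where each $\eta_i$ runs over the characters of $U^*/C$, with $\eta_i(0)=0$. If all
$\eta_i$ are trivial, the inner sum is at least $|U|^M-r|U|^{M-1}$. Otherwise choose
$z\in U^M$ with all $y_i\cdot z\neq0$, and sum along the lines $x+Uz$. The elements
$a_i=(y_i\cdot x)/(y_i\cdot z)$ are distinct unless $x$ lies in one of $\binom r2$
hyperplanes. For distinct $a_i$, Weil's bound \cite[Theorem 5.41]{LN} gives
$|\sum_{u\in U}\prod_i\eta_i(u+a_i)|\leq (r-1)|U|^{1/2}$. So the inner sum is
$O(r^2|U|^{M-1/2})$, and the count is positive for large $|U|$.
\qed

\section{Main results}

The two theorems below are proved in Section~4.

\begin{thm}\label{one}
Let $q$ be a prime power and let $d\equiv5\pmod 6$ be positive. If $q\equiv1\pmod4$,
assume that $d$ is sufficiently large in terms of $q$. Put
$(g,h,\rho)=(q-1,\,q^2,\,q^{d-2})$. Then $t$ is an integer, and for every group $T$ of
order $t$ the group $T\times\F_q^d$ contains a difference set with parameters
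$(\ref{par})$.
\end{thm}

For $d=5$ and $q\not\equiv1\pmod4$ the parameters are
\[
\bigl(q^5(q^2+2q+2),\ \ q^3(q^3+q^2-1),\ \ q^3(q^2-1)\bigr).
\]
For $q=2$ this is the Davis--Jedwab parameter set $(320,88,24)$. For $q=3$ and $q=4$ we
find a $(4131,945,216)$ difference set in $\Z_{17}\times\Z_3^5$ and a
$(26624,5056,960)$ difference set in $\Z_{13}\times\Z_2^{11}$.

\begin{thm}\label{two}
Let $h=2^a\geq8$, and let $g$ be odd with $0<g<h-1$. Let $\rho=2^j$, with $j$
sufficiently large in terms of $h$. If $t$ is an integer, then for every group $T$ of
order $t$ the group $T\times\F_2^{a+j}$ contains a difference set with parameters
$(\ref{par})$.
\end{thm}

The number $t$ is an integer if and only if
\begin{equation}\label{cong}
\rho\equiv1\pmod g\qquad\mbox{and}\qquad\rho\equiv-1\pmod{h-g}.
\end{equation}
For instance, $(g,h)=(11,16)$ requires $j\equiv10\pmod{20}$, and $(g,h)=(3,32)$ requires
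$j\equiv14\pmod{28}$. The excluded value $g=h-1$ is McFarland's case. Since $k/v$ tends
to $g/h$, different pairs $(g,h)$ give different families. We have not computed the
thresholds in the two theorems, and for $q\equiv1\pmod4$ we do not know whether small
values of $d$ are possible.

\begin{cor}
The parameters in Theorem~\ref{one} with $q\geq3$, and those in Theorem~\ref{two} with
$g\neq h/2-1$ and $j$ large, satisfy $\gcd(v,n)>1$. Neither they nor their complements
belong to any of the five families of Section~1.
\end{cor}
{\bf Proof}.
Clearly $\rho$ divides $v$ and $n$. The values of $\lambda/(\rho(\rho+1))$ for the
difference set and its complement are
\[
c=\frac{g}{h-g}\qquad\mbox{and}\qquad c'=\frac{(h-g)(\rho-1)}{g(\rho+1)}.
\]
The values in the table are at least $1/3$, those above $1$ are integers, and their only
limit point is $1$. In Theorem~\ref{one} we have $c\leq2/7$. Also $q<c'<q+1$, because
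$\rho-1>2q(q-1)$. In Theorem~\ref{two} the number $r$ must be a power of $2$, and $g$ and
$h-g$ are odd and coprime, so $c$ is in the table only if $g=h/2-1$. Finally, $c'$
increases strictly with $j$ to the limit $(h-g)/g\neq1$, so it is in the table for only
finitely many $j$.
\qed

\begin{cor}
In Theorem~\ref{one} with $q$ even, and in Theorem~\ref{two}, there is also a strongly
regular graph with parameters $(v,k,\lambda,\lambda)$.
\end{cor}
{\bf Proof}.
Both theorems are obtained from Lemma~\ref{assemble}. Here $t$ is even, so in the proof
of that lemma we can take $L$ symmetric with a constant diagonal, as in Wallis's
construction \cite{Wa}. The matrices $M_\tau$ are symmetric in characteristic two. Since
$g+1<h$, we may translate the set $D_\tau$ used on the diagonal so that it avoids $0$.
Then $N$ is an adjacency matrix with $N^2=\rho^2I+\lambda J$.
\qed

\section{The proof}

By Lemma~\ref{assemble} it suffices to construct partitions of projective spaces. We do
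this explicitly when $q\not\equiv1\pmod 4$. Then we prove a general existence result,
and apply it to the two remaining cases.

\subsection{Theorem~\ref{one} for $q\not\equiv1\pmod4$}

Put $X=\F^2$, and let ${\cal U}$ contain one vector from each point of $P(X)$.

\medskip\noindent
{\bf Claim 1.} {\em There are invertible linear maps $M_u:X\to X$ $(u\in{\cal U})$ such
that (a) for each $x\neq0$ the vectors $M_ux$ represent every point of $P(X)$ once, and
(b) the vectors $p_u=M_uu$ represent every point of $P(X)$ once.}

\smallskip\noindent
{\bf Proof}.
Identify $X$ with $\F_{q^2}$, and $P(X)$ with $\Z_{q+1}$ by means of a primitive
element. Multiplications induce the maps $i\mapsto i+j$, and $x\mapsto x^q$ induces
$i\mapsto-i$. For even $q$, let $\Gamma$ be the cyclic group of the maps $i\mapsto i+j$.
For $q\equiv3\pmod4$, let $\Gamma$ be the dihedral group of the maps $i\mapsto i+2j$ and
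$i\mapsto-i+2j+1$. In both cases $\Gamma$ acts regularly on $P(X)$.

Hall and Paige \cite{HP} proved that a finite solvable group whose Sylow $2$-subgroups
are trivial or noncyclic has a permutation $\theta$ for which
$\gamma\mapsto\theta(\gamma)\gamma$ is also a permutation. This applies to $\Gamma$. Fix
a point $o$, and for $\spn u=\gamma(o)$ let $M_u$ be a linear map inducing
$\theta(\gamma)$. Then (a) follows from regularity, and (b) from the choice of $\theta$.
\qed

\noindent
{\bf Claim 2.} {\em $P(\F^5)$ can be partitioned into $(q+1)^2$ stars and one open star.}

\smallskip\noindent
{\bf Proof}.
Write $\F^5=\F\oplus X\oplus X$. For each $u\in{\cal U}$ take the following $q+1$ stars.
\begin{center}
\begin{tabular}{cll}
type & centre & lines joining the centre to\\ \hline
1 & $(0,0,p_u)$ & $(0,u,y)$ with $y\notin\spn{p_u}$\\
2 & $(0,u,0)$ & $(1,0,\nu p_u)$ with $\nu\neq0$\\
3 & $(0,u,\mu p_u)$, $\mu\neq0$ & $(1,x,\mu M_ux)$ with $x\notin\spn u$
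\end{tabular}
\end{center}
Each centre has $q-1$ lines. In type 1 they correspond to the nonzero cosets of
$\spn{p_u}$, and in type 3 to the nonzero cosets of $\spn u$. The points $(1,x,0)$ form
an affine plane, which is an open star.

We check that all other points are covered. A point $(0,0,y)$ is a centre by (b). A
point $(0,u,y)$ is a centre if $y\in\spn{p_u}$, and lies in a star of type 1 otherwise.
Consider $(1,x,y)$ with $y\neq0$. If $x=0$, it lies in a star of type 2 by (b). If
$x\neq0$, then $y=\mu M_ux$ for some $u$ and some $\mu\neq0$, by (a). The point lies in
a star of type 3 if $x\notin\spn u$, and in one of type 2 if $x\in\spn u$. Since
\[
(q+1)^2(q^2-q+1)+q^2=q^4+q^3+q^2+q+1,
\]
no point is covered twice.
\qed

\noindent
{\bf Claim 3.} {\em $P(\F^6)$ can be partitioned into stars.}

\smallskip\noindent
{\bf Proof}.
Write $\F^6=X\otimes\F^3$. The incidence graph of the plane $P(\F^3)$ is regular and
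bipartite, so it has a perfect matching. Write each line as $\spn{w,w'}$, where $w$ is
the point matched to it. For each line and each $u\in{\cal U}$, take the star with
centre $u\otimes w$ whose lines join the centre to the points $x\otimes w+u\otimes w'$
with $x\notin\spn u$. Every tensor of rank one spans a centre. A tensor of rank two lies
in $X\otimes\spn{w,w'}$ for some line, so it is a multiple of some
$x\otimes w+u\otimes w'$ with $x\notin\spn u$. Thus all points are covered, and
$(q+1)(q^2+q+1)(q^2-q+1)=|P(\F^6)|$ shows that we have a partition.
\qed

Starting from Claim 2, we apply Lemma~\ref{lift} repeatedly with $W=\F^6$. This
partitions $P(\F^d)$ into stars and one open star for every $d\equiv5\pmod6$.
Lemmas~\ref{assemble} and~\ref{star} finish this case.

\subsection{Partitions in large dimension}

We regard multisets of points as elements of the free abelian group on the points.

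\begin{prp}\label{exist}
Let $S\subseteq P(\F^m)$ and $S'$ be patterns, and suppose $e=|S|$ is coprime to $q$.
Suppose that for some space $V_0$ with $\dim V_0\geq m$, the complement $R$ in $P(V_0)$
of some copy of $S'$ is an integer combination of images of $S$. Then for every
sufficiently large $d$ such that $e$ divides $|P(\F^d)|-|S'|$, the space $P(\F^d)$ can
be partitioned into one copy of $S'$ and copies of $S$.
\end{prp}

Call a set of points {\em tileable} if it is a disjoint union of copies of $S$. We first
build a set that absorbs $R$, and then make this set part of a partition.

\medskip\noindent
{\bf Claim 4.} {\em There are a space $Y$ and a set
$A\subseteq P(V_0\oplus Y)\setminus P(V_0)$ such that $A$ and $A\cup R$ are both
tileable.}

\smallskip\noindent
{\bf Proof}.
Let $s_1,\ldots,s_e$ represent the points of $S$. Choose a linear form $\pi$ with
$\pi(s_1)=1$, and write $\bar x$ for the class of $x$ in $\F^m/\spn{s_1}$. If a linear
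map $\Psi$ on $\F^m\otimes\F^m$ is nonzero on all $s_i\otimes s_j$, we call the
$e\times e$ array of points $\Psi(s_i\otimes s_j)$ a {\em grid}. Its rows and its
columns are images of $S$. We construct grids of three kinds, adding a new direct
summand to $Y$ for each grid.

Write $R$ as a sum of images with signs $\pm1$. For each term $\pm\varphi(S)$ define
\[
\Psi(x\otimes y)=\pi(x)\varphi(y)+\bar x\otimes y,
\]
where the last term lies in the new summand. Call this grid positive or negative
according to the sign. Its first row is $\varphi(S)$. Each column is given by an
injective linear map $x\mapsto\Psi(x\otimes s_j)$, and has only its first point in
$P(V_0)$. The points outside the first row have nonzero components $\bar s_i\otimes s_j$
in the new summand. These components determine the column, so the points are distinct.

We can match every column of a negative grid with its own column of a positive grid
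having the same first point, so that the first points of the unmatched columns are the
points of $R$, each once. Let $\alpha$ and $\beta$ be the injective maps of a matched
positive and negative column, scaled so that $\alpha(s_1)=\beta(s_1)=z$. Define a
{\em linking} grid by
\[
\Psi(x\otimes y)=\pi(x)\alpha(y)+\pi(y)\beta(x)-\pi(x)\pi(y)z+\bar x\otimes\bar y,
\]
again with the last term in a new summand. Its first row is $\alpha(S)$ and its first
column is $\beta(S)$. The map $\Psi$ is injective, because $\spn z$, $\alpha(\ker\pi)$,
$\beta(\ker\pi)$ and the new summand are independent. So the points of the grid are
distinct. Those outside the first row and column have a nonzero component in the new
summand, and occur in no other grid.

Let $A$ be the set of all grid points outside $P(V_0)$. Then $A$ is partitioned by rows
$2,\ldots,e$ of the positive grids and rows $2,\ldots,e$ of the linking grids. The set
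$A\cup R$ is partitioned by rows $2,\ldots,e$ of the negative grids, columns
$2,\ldots,e$ of the linking grids, and the unmatched columns of the positive grids.
\qed

\noindent
{\bf Claim 5.} {\em For some space $U$, the set $R\cup(P(V_0\oplus U)\setminus P(V_0))$
is tileable.}

\smallskip\noindent
{\bf Proof}.
Since $e$ is coprime to $q$, we can choose $\delta$ such that $E=(q^\delta-1)/(q-1)$ is
a multiple of $e$ and $E\geq|A|$. By adding copies of $S$ in new summands of $Y$, we may
assume $|A|=E$. Represent the points of $A$ by vectors $(x,y)\in V_0\oplus Y$, scaled so
that proportional second components are equal.

Give $V_0$ the structure of an extension field of $\F$, and fix an injective linear map
$\iota:\F^m\to V_0$. Consider a copy $s\mapsto(\varphi(s),\varphi'(s))$ in the partition
of $A$, and take the representatives $s$ of $S$ that give the chosen vectors. For each
nonzero $c\in V_0$ add a companion copy
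\[
s\mapsto(\varphi(s)+c\,\iota(s),\ s),
\]
with the same representatives, where the second component lies in a new summand of $Y$.
The copies in $A$ and their companions give a list of vectors $(x,y)$ in which every
$x\in V_0$ occurs exactly $E$ times. Distinct second components in the list span
distinct points.

We give each second component $y$ a label $\ell(y)\in\{1,\ldots,E\}$, so that every pair
$(x,\ell)$ arises exactly once from the list. To do so, first give distinct labels to
the distinct second components in $A$, of which there are at most $E$. Each second
component of a companion occurs only once in the list, so these can take the labels that
remain for each $x$.

Let $U$ be the field of order $q^{\delta u}$, where $u\equiv1\pmod{q-1}$ is large. The
subgroup $C$ of index $q^\delta-1$ in $U^*$ has order congruent to $1$ modulo $q-1$.
Hence $C\cap\F^*=\{1\}$, and $C\F^*$ has index $E$. Let $z_1,\ldots,z_E$ represent its
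cosets. Every point outside $P(V_0)$ is then spanned by a unique vector $(x,cz_\ell)$
with $c\in C$. By Lemma~\ref{weil} there is a linear map $\psi:Y\to U$ with
$\psi(y)\in z_{\ell(y)}C$ for every second component $y$. The maps
\[
(x,y)\mapsto(x,c\,\psi(y))\qquad(c\in C)
\]
therefore turn our copies into a partition of $P(V_0\oplus U)\setminus P(V_0)$. The map
with $c=1$ fixes $V_0$ and is injective on the points of $A\cup R$. So we may replace
the image of the partition of $A$ by the image of the partition of $A\cup R$.
\qed

\noindent
{\bf Proof of Proposition~\ref{exist}}.
Claim 5 gives the required partition in one dimension $d_1\geq m$. If $d>d_1$ also
satisfies the divisibility condition, then $e$ divides $(q^{d-d_1}-1)/(q-1)$. Let $W$ be
the field of order $q^{d-d_1}$. The subgroup $C$ of index $e$ in $W^*$ contains $\F^*$.
For large $d$, Lemma~\ref{weil} gives a copy of $S$ with one point in each coset of $C$.
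Its multiples by the elements of $C/\F^*$ partition $P(W)$. Now apply Lemma~\ref{lift}
to $W\oplus\F^{d_1}$.
\qed

In the last two subsections, $\equiv$ between combinations of points denotes congruence
modulo integer combinations of images of $S$ in $V_0$. We must show that $R\equiv0$.

\subsection{Theorem~\ref{one} for odd $q$}

Let $S$ be the star pattern, so that $e=q^2-q+1$, and let $S'$ be the open star pattern.
The counts in Claims 2 and 3 show that $e$ divides $|P(\F^d)|-q^2$ whenever
$d\equiv5\pmod6$. Take $V_0$ of such a dimension, at least $q+1$.

For any lines $L_1,\ldots,L_{q-1}$ through a point $x$, not necessarily distinct,
$L_1+\cdots+L_{q-1}-(q-2)x$ is an image of $S$. Changing one line shows that
intersecting lines are congruent. Hence all lines are congruent to one line $L$, and
$(q-2)x\equiv(q-1)L$ for every point $x$. A plane through $x$ is congruent to
$(q+1)L-qx$. For any two points $x$ and $y$ we thus have
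\[
(q-2)(x-y)\equiv0\qquad\mbox{and}\qquad q(x-y)\equiv0.
\]
Since $q$ is odd, $x\equiv y$. So $ex\equiv0$ and $R\equiv|R|x\equiv0$. Now
Proposition~\ref{exist} and Lemma~\ref{assemble} complete the proof of
Theorem~\ref{one}.

\subsection{Theorem~\ref{two}}

Now $q=2$, so points are nonzero vectors. We first show that (\ref{cong}) forces
$g\equiv3\pmod4$. Since $h-g\equiv-g\pmod 8$, the Jacobi symbols $(2/g)$ and $(2/(h-g))$
are equal. Taking $j$-th powers and using (\ref{cong}) gives $(-1/(h-g))=1$. Hence
$h-g\equiv1\pmod4$, as required.

Consider the binary tree whose nodes at depth $\ell$ $(0\leq\ell\leq a)$ are the pairs
$(\ell,r)$ with $0\leq r<2^\ell$. The children of $(\ell,r)$ are $(\ell+1,r)$ and
$(\ell+1,r+2^\ell)$. For $0\leq K\leq h$, the {\em weight} of $(\ell,r)$ is the number
of integers $i$ with $0\leq i<K$ and $i\equiv r\pmod{2^\ell}$. The weight of an inner
node is the sum of the weights of its children, and these differ by at most $1$. Let
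$\F_2^{h-1}$ have a basis $b_\nu$ indexed by the inner nodes, and put
\[
S_K=\bigcup_{\nu}\ \bigl(b_\nu+\spn{b_\mu:\mu\mbox{ is a proper ancestor of }\nu}\bigr),
\]
where $\nu$ runs over the inner nodes of odd weight. The union is disjoint.

\medskip\noindent
{\bf Claim 6.} {\em $S_K$ is a $(K,h)$-pattern.}

\smallskip\noindent
{\bf Proof}.
A vector $x$ defines a path from the root to a leaf: at node $\nu$ we move to the first
child if $x_\nu=0$, and to the second if $x_\nu=1$. Let $f(x)\in\{0,1\}$ be the weight
of the leaf reached. Along the path, the weight divided by $2^{a-\ell}$ starts at $K/h$
and ends at $f(x)$. At a node $\nu$ of depth $\ell$ it changes by $(-1)^{x_\nu}2^{\ell-a}$
if $\nu$ has odd weight, and by $0$ otherwise. The indicator that the path visits $\nu$
is $2^{-\ell}\prod_\mu(1\pm(-1)^{x_\mu})$, with $\mu$ running over the proper ancestors
of $\nu$. Expanding these products gives $f=K/h+\frac1h\sum_{s\in S_K}\pm\chi_s$.
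\qed

Take $S=S_g$ and $S'=S_{g+1}$. Then $e=g(h-g)$ is odd, and $e$ divides $2^{a+j}-1-|S'|$
exactly when $t$ is an integer. This condition is periodic in $j$, so we can choose a
space $V_0\supseteq\F_2^{h-1}$ for which $e$ divides $|R|$, where
$R=P(V_0)\setminus S'$. For a subspace $B$, write $[B]$ for the formal sum of its
nonzero vectors.

Let $w$ be the position of the lowest zero binary digit of $g$. Since $g\equiv3\pmod 4$
and $g<h-1$, we have $2\leq w<a$. For $\ell<a$, let $o_\ell$ be the number of nodes at
depth $\ell$ that have odd weight for $K=g$. Then $o_\ell=1$ for $\ell<w$, and
$o_w=2^w-1$. Also every $o_\ell$ is odd, because the weights at each depth add up to $g$.

Let $B_0\subset B_1\subset\cdots\subset B_a$ be subspaces of $V_0$ with
$\dim B_\ell=\ell$. Send each $b_\nu$ of depth $\ell$ to a vector of
$B_{\ell+1}\setminus B_\ell$. This gives an image of $S$, and hence, with $o_a=0$,
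\begin{equation}\label{flag}
0\equiv\sum_{\ell=0}^{a-1}o_\ell([B_{\ell+1}]-[B_\ell])
=(2-2^w)[B_w]+\sum_{\ell=w+1}^{a}(o_{\ell-1}-o_\ell)[B_\ell].
\end{equation}

\noindent
{\bf Claim 7.} {\em $2^{a-1}R\equiv0$.}

\smallskip\noindent
{\bf Proof}.
In the image just described, send one node of odd weight at depth $a-1$ to any other
vector outside $B_{a-1}$. Taking the difference shows that $[B]\equiv[B']$ whenever $B$
and $B'$ have dimension $a$ and meet in dimension $a-1$. Any two subspaces of dimension
$a$ are joined by a chain of such steps, so they are all congruent.

Let $x$ and $y$ be points of a subspace $Z$ of dimension $a+1$. The $2^a-1$ hyperplanes
of $Z$ through $x$ have sum $(2^{a-1}-1)[Z]+2^{a-1}x$, and likewise for $y$. Therefore
$2^{a-1}x\equiv2^{a-1}y$. As $e$ divides $|R|$, we get
$2^{a-1}R\equiv2^{a-1}(|R|/e)S\equiv0$.
\qed

\noindent
{\bf Claim 8.} {\em Some odd multiple of $R$ is congruent to $0$.}

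\smallskip\noindent
{\bf Proof}.
Call a combination of points {\em negligible} if it has an odd multiple congruent to
$0$. The negligible combinations form a group that is closed under division by odd
integers. We use the following averaging. If a subspace $Z$ is given the structure of a
field, then the $|Z|-1$ nonzero multiples of a set $H\subseteq P(Z)$ have sum $|H|\,[Z]$.

Averaging $S$ in $V_0$ gives $e[V_0]\equiv0$, so $[V_0]$ is negligible. Next let
$\dim B=a$. All multiples of $B$ are congruent to it, so
$(|V_0|-1)[B]\equiv(2^a-1)[V_0]$, and $[B]$ is negligible.

By (\ref{flag}), we have $(2^w-2)[B]\equiv(2^w-2)[B']$ for any two subspaces of
dimension $w$ that lie in a common subspace of dimension $w+1$. Using chains, this holds
for any two subspaces of dimension $w$. Averaging in $V_0$ shows that $(2^w-2)[B]$ is
negligible. Since $w\geq2$, so is $2[B]$. Averaging $B$ inside a larger subspace $Z$ now
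shows that $2[Z]$ is negligible whenever $\dim Z\geq w$.

Finally, passing from $K=g$ to $K=g+1$ changes only the weights on the path to the leaf
$(a,g)$. At depth $\ell$ the weight increases from $\lfloor g/2^\ell\rfloor$ by one. Let
$B_\ell$ be spanned by the basis vectors of the first $\ell$ nodes of this path. Then
\[
S'-S=\sum_{\ell=0}^{a-1}(-1)^{\lfloor g/2^\ell\rfloor}([B_{\ell+1}]-[B_\ell]).
\]
Here $[B_0]=0$, and the coefficient of $[B_\ell]$ is zero for $0<\ell<w$ and even for
$w\leq\ell<a$. So $S'$ is negligible, and hence so is $R=[V_0]-S'$.
\qed

Claims 7 and 8 give $R\equiv0$. Proposition~\ref{exist} and Lemma~\ref{assemble} now
prove Theorem~\ref{two}.
\qed

\end{document}
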